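\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\MR}{\mathrm M_{\mathcal R}}
\newcommand{\M}{\mathrm M}
\newcommand{\1}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Optimal exponents for the strong maximal function]{Weighted Lorentz spaces: optimal mixed $A_p-A_\infty$ exponents for the strong maximal function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal exponents in the mixed $A_p-A_\infty$ estimate for the strong maximal operator of $\R^n$ on weighted Lorentz spaces, when $n=2$ or $1<p<2$. Namely, for every $\eps>0$,
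\[
\|\MR\|_{L^{p,q}(w)}\lesssim [w]_{A_{p,\cR}}^{\frac1p+\eps}\,[\sigma]_{A_{\infty,\cR}}^{\frac1{\min(p,q)}+(1-\frac1n)(\frac1p-\frac1q)_+},\qquad \sigma=w^{1-p'} .
\]
It follows that in every dimension the critical power of the $A_2$ constant is $1$ for the strong type and $1-\frac1{2n}$ for the weak type. In the remaining range we obtain an $L^p(w)$ bound whose exponent does not depend on the dimension.
\end{abstract}
\maketitle

\section{Introduction}

The model for our problem is the Hardy--Littlewood maximal operator over cubes. Muckenhoupt \cite{M} showed that it is bounded on $L^p(w)$ exactly when $w\in A_p$, and Buckley \cite{B} found the optimal growth $[w]_{A_p}^{1/(p-1)}$ of its norm. Hyt\"onen and P\'erez \cite{HP} refined this to $([w]_{A_p}[\sigma]_{A_\infty})^{1/p}$, where $\sigma=w^{1-p'}$. The qualitative theory in Lorentz spaces is due to Chung, Hunt and Kurtz \cite{CHK}. Accomazzo, Duoandikoetxea, Nieraeth, Ombrosi and P\'erez \cite{ADNOP} proved that the norm on $L^{p,q}(w)$ is at most a constant times
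\begin{equation}\label{cubes}
[w]_{A_p}^{\frac1p}[\sigma]_{A_\infty}^{\frac1{\min(p,q)}},
\end{equation}
and that both exponents are sharp.

Much less is known for the strong maximal operator
\[
\MR f(x)=\sup_{R\ni x}\av{|f|}_R ,
\]
where $R$ runs over the axis-parallel rectangles of $\R^n$ and $\av{g}_R$ is the average of $g$ on $R$. The relevant constants are
\[
[w]_{A_{p,\cR}}=\sup_R\av{w}_R\av{\sigma}_R^{p-1},\qquad
[\sigma]_{A_{\infty,\cR}}=\sup_R\frac1{\sigma(R)}\int_R\MR(\sigma\1_R).
\]
We use three known facts, for which see \cite{LPR,ADNOP}. The first two are
\begin{equation}\label{known}
\|\MR\|_{L^p(w)}\lesssim_n (p')^n[w]_{A_{p,\cR}}^{\frac n{p-1}},\qquad
[\sigma]_{A_{\infty,\cR}}\lesssim_n[w]_{A_{p,\cR}}^{\frac1{p-1}} .
\end{equation}
The third is the reverse H\"older inequality of Luque, P\'erez and Rela.

\begin{theorem}[\cite{LPR}]\label{RH}
If $r>1$ and $r'\ge 2^{n+1}[\sigma]_{A_{\infty,\cR}}$, then $\av{\sigma^r}_R^{1/r}\le2\av{\sigma}_R$ for all rectangles $R$.
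\end{theorem}

For rectangles, the general theorem of \cite{ADNOP} gives
\begin{equation}\label{old}
\|\MR\|_{L^{p,q}(w)}\lesssim \log(e+[w]_{A_{p,\cR}})^{\frac1{\min(p,q)}}\,[w]_{A_{p,\cR}}^{\frac1p+\frac{n-1}{p-1}}[\sigma]_{A_{\infty,\cR}}^{\frac1{\min(p,q)}},
\end{equation}
and the exponent $\frac n{p-1}$ in \eqref{known} was expected there to be sharp. Ombrosi and Rey \cite{OR} recently showed that it is not. They lowered it to
\[
\frac n{p-1}-\frac{\lfloor n/2\rfloor}{2p(p-1)},
\]
and lowered the weak type exponent $\frac1p+\frac{n-1}{p-1}$ by the same amount. For $n=p=2$ their exponents are $7/4$ and $5/4$. In the other direction, Lerner \cite{L} constructed weights in the plane with arbitrarily large $A_{2,\cR}$ constant and
\begin{equation}\label{lerner}
\|\MR\|_{L^2(w)}\gtrsim [w]_{A_{2,\cR}}\sqrt{\log [w]_{A_{2,\cR}}}.
\end{equation}
So Buckley's bound itself fails for rectangles, which answers a question from \cite{LPR}. The critical exponent was only known to lie between $\frac1{p-1}$ and the value of Ombrosi and Rey.

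The purpose of this paper is to show that it is $\frac1{p-1}$ when $n=2$ or $p\le2$, and to find the counterpart of \eqref{cubes} for rectangles. For $q\le p$ the exponents turn out to be those of the cubic case. For $q>p$, and for the weak type, a dimensional term appears.

\section{Statement of the main results}

We use the Lorentz quasi-norm
\[
\|f\|_{L^{p,q}(w)}=\Big(p\int_0^\infty t^q\,w(\{|f|>t\})^{q/p}\,\frac{dt}t\Big)^{1/q},
\]
with the usual supremum if $q=\infty$. For $n\ge2$, $1<p<\infty$ and $0<q\le\infty$ put
\[
\gamma=\frac1{\min(p,q)}+\Big(1-\frac1n\Big)\Big(\frac1p-\frac1q\Big)_+,\qquad
\kappa=\begin{cases}1&\text{if $n=2$ or $p<2$,}\\2&\text{otherwise.}\end{cases}
\]

\begin{theorem}\label{main}
Let $w\in A_{p,\cR}$ and $\sigma=w^{1-p'}$.

1) For every $\eps>0$,
\begin{align}
\|\MR\|_{L^{p,q}(w)}&\lesssim_{n,p,q,\eps}[w]_{A_{p,\cR}}^{\frac\kappa p+\eps}\,[\sigma]_{A_{\infty,\cR}}^{\gamma},\label{m1}\\
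\|\MR\|_{L^p(w)\to L^{p,\infty}(w)}&\lesssim_{n,p,\eps}[w]_{A_{p,\cR}}^{\frac\kappa p+\eps}\,[\sigma]_{A_{\infty,\cR}}^{\frac1p(1-\frac1n)}.\label{m2}
\end{align}

2) When $\kappa=1$ the exponents are optimal. If $\frac1p$, or the exponent of $[\sigma]_{A_{\infty,\cR}}$, is replaced by a smaller number, then the estimate fails for small $\eps$.
\end{theorem}

Setting $n=1$ in the formula for $\gamma$ gives the exponent in \eqref{cubes}. In terms of the $A_p$ constant alone, the result extends to $p=2$ in all dimensions.

\begin{corollary}\label{pure}
Suppose that $n=2$ or $1<p\le2$. For every $\eps>0$,
\begin{gather*}
\|\MR\|_{L^p(w)}\lesssim[w]_{A_{p,\cR}}^{\frac1{p-1}+\eps},\qquad
\|\MR\|_{L^{p,q}(w)}\lesssim[w]_{A_{p,\cR}}^{\frac1p+\frac\gamma{p-1}+\eps},\\
\|\MR\|_{L^p(w)\to L^{p,\infty}(w)}\lesssim[w]_{A_{p,\cR}}^{\frac1p+\frac{n-1}{np(p-1)}+\eps}.
\end{gather*}
Each of these is false for every $\eps<0$.
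\end{corollary}

By \eqref{lerner}, after adding dummy variables, $\eps=0$ is not allowed for $p=q=2$. Thus, in every dimension $n\ge2$, the inequality $\|\MR\|_{L^2(w)}\lesssim[w]_{A_{2,\cR}}^\alpha$ holds if and only if $\alpha>1$. In the plane the exponents $7/4$ and $5/4$ of \cite{OR} become $1+\eps$ and $3/4+\eps$. The case $\kappa=2$ of Theorem \ref{main} and \eqref{known} give the following.

\begin{corollary}\label{dimfree}
For all $n\ge2$, $1<p<\infty$ and $\eps>0$,
\[
\|\MR\|_{L^p(w)}\lesssim[w]_{A_{p,\cR}}^{\frac1{p-1}+\frac1p+\eps}.
\]
\end{corollary}

These results improve the exponents in \eqref{old} and in \cite{OR} for all $n\ge2$ and all $p$.

\begin{remark}
Two questions are left open. For $n\ge3$ and $p>2$ we only know that the critical exponent lies between $\frac1{p-1}$ and $\frac1{p-1}+\frac1p$. We expect that $\kappa=1$ is always admissible. Also, we do not determine the true size of the factor $[w]_{A_{p,\cR}}^\eps$.
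\end{remark}

The proof has two independent parts. Proposition \ref{compare} bounds the $w$-measure of a level set by the Lebesgue measure of slightly higher level sets. It replaces the C\'ordoba--Fefferman selection by fractional coverings built from stopping times. It uses the exponential square estimate of Chang, Wilson and Wolff \cite{CWW}, and a cut-off argument in the spirit of Merryfield \cite{Me}. Proposition \ref{lebesgue} then estimates the Lebesgue measure by induction on the dimension. Its starting point is that concentration in complementary sets of variables multiplies. The closest earlier idea is the observation in \cite{OR} that intersections of crossing rectangles form a new sparse family.

From now on $A=[w]_{A_{p,\cR}}$, $K=[\sigma]_{A_{\infty,\cR}}$ and $B=10A$. The letters $c,C$ denote positive constants that do not depend on the weight or the function. We write $X\lessapprox Y$ if $X\le C_\eps B^\eps Y$ for every $\eps>0$. Note that $1\le K\le B^C$.

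\section{Proof of the main results}

By the one-third trick in each variable and monotone convergence, it is enough to prove the $L^p$ and weak $L^p$ estimates, with uniform constants, for a finite dyadic model $\M$ of $\MR$. Until the end of the proof of \eqref{m2}, a \emph{rectangle} is a dyadic rectangle inside a fixed dyadic cube, with sides not shorter than a fixed length. The shortest intervals are called \emph{leaves}, and a product of leaves is a \emph{cell}.

We write $g_Q=\av g_Q$ and $Q_S=\prod_{i\in S}Q_i$. If $I$ has halves $I^\pm$, let $d_Ig=\frac12(g_{I^+}-g_{I^-})$. If $I$ is a leaf, let $d_Ig=g_I$. Put $d_Q=d_{Q_1}\cdots d_{Q_n}$, each factor acting in its own variable. Define
\[
\rho_i^g(Q)=\max_{P\supset\prod_{j\ne i}Q_j}|\av{d_{Q_i}g}_P|^2,\qquad
S_ig(x)^2=\sum_{I\ni x_i}\ \max_{P\ni (x_j)_{j\neq i}}|\av{d_Ig}_P|^2,
\]
where $P$ is a rectangle in the variables $x_j$, $j\ne i$. Then
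\begin{equation}\label{S}
\sum_{Q\ni x}\prod_i\rho_i^g(Q)\le\prod_iS_ig(x)^2,\qquad
\|S_ig\|_s\le C(ss')^C\|g\|_s\quad(1<s<\infty).
\end{equation}
The second estimate follows from the Fefferman--Stein vector-valued maximal inequality \cite{FS} in each variable $x_j$, $j\neq i$, and the dyadic square function estimate in $x_i$.

\subsection*{Fractional coverings}

\begin{lemma}\label{stop}
Let $D$ be a function on an interval $I_0$. Let $\lambda>0$ and $v>0$ satisfy $v\le\lambda^2$ and $2\lambda\le|D_{I_0}|$, and let $\mathcal Y$ be a family of intervals. There is a decomposition $\1_{I_0}=\sum_I\omega(I)\1_I$ with $\omega\ge0$, whose pieces (the $I$ with $\omega(I)>0$) are of three kinds.
\begin{itemize}
\item Regular pieces satisfy $\omega(I)\le|d_ID|^2/v$.
\item Exceptional pieces have total length at most $2e^{-\lambda^2/2v}|I_0|$.
\item Forced pieces are maximal members of $\mathcal Y$ in $I_0$.
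\end{itemize}
Only the forced pieces belong to $\mathcal Y$, and every piece satisfies $|D_I-D_{I_0}|\le2\lambda$.
\end{lemma}

\begin{proof}
Descend from $I_0$ with an initial budget $1$. Suppose that $I$ is reached with a positive budget. If $I\in\mathcal Y$, call it forced. If not, and $|D_I-D_{I_0}|>\lambda$, call it exceptional. In both cases $I$ receives the whole budget. Otherwise $I$ receives the smaller of the budget and $|d_ID|^2/v$, and the rest is passed to each half. A leaf always exhausts the budget, because in this last case $|d_ID|\ge\lambda$.

If $I$ is reached with a positive budget, then $\sum_{I\subsetneq I'\subset I_0}|d_{I'}D|^2<v$. In particular $|D_I-D_{I_0}|\le\lambda+\sqrt v\le 2\lambda$. Since $\cosh t\le e^{t^2/2}$, the quantity
\[
\exp\Big(s(D_I-D_{I_0})-\frac{s^2}2\sum_{I\subsetneq I'\subset I_0}|d_{I'}D|^2\Big)
\]
is a supermartingale. Taking $s=\pm\lambda/v$ bounds the length of the exceptional pieces.
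\end{proof}

\begin{lemma}\label{cover}
Let $g\ge0$, let $\Omega$ be a union of rectangles with $g_R\ge1$, and let $Y\subset\Omega$. Let $\mathcal G_t$ be the family of rectangles $Q\subset\Omega$ that meet $Y$ and have $g_Q\ge t$. There are numbers $\theta_Q\ge0$, $Q\in\mathcal G_{1/2}$, such that
\[
\sum_Q\theta_Q\1_Q\ge\1_Y,\qquad
\sum_Q\theta_Q|Q|\lesssim_n\Sigma:=\sum_{Q\in\mathcal G_{1/2}}|Q|\prod_i\rho_i^g(Q).
\]
\end{lemma}

\begin{proof}
Let $V(t)$ be the least value of $\sum\theta_Q|Q|$ among such fractional coverings of $Y$ by $\mathcal G_t$. Then $V(t)\le V(1)<\infty$ for $t\le1$. Let $\frac12\le t'<t\le1$, $\lambda=(t-t')/2n$ and $v=\tau\lambda^2$, with $\tau\le1$ to be chosen.

Given $R\in\mathcal G_t$, apply Lemma \ref{stop} with $\mathcal Y=\emptyset$ on $R_1$, to the average of $g$ over the other sides. This splits $R$ in the first variable. Split each regular piece in the second variable in the same way, and so on, multiplying the weights. All the pieces have average at least $t'$. A piece $Q$ that is regular at all $n$ stages has weight at most $v^{-n}\prod_i\rho_i^g(Q)$, a bound that does not depend on $R$. The weighted sum $e_R$ of the indicators of the other pieces has $\int e_R\le2ne^{-1/2\tau}|R|$.

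Let $\theta$ be optimal for $V(t)$. For $y\in Y$, average these decompositions over $R\ni y$ with weights proportional to $\theta_R$. We obtain
\begin{equation}\label{merge}
1\le v^{-n}\sum_{Q\in\mathcal G_{t'}}\prod_i\rho_i^g(Q)\,\1_Q(y)+\sum_R\theta_Re_R(y).
\end{equation}
For a small $\tau=\tau(n)$ this gives $V(t')\le C(t-t')^{-2n}\Sigma+2^{-2n-1}V(t)$. Iterating along $t_j=1-2^{-j-1}$, $j\ge0$, yields $V(\frac12)\lesssim\Sigma$.
\end{proof}

\begin{corollary}\label{union}
If $u\in A_{s,\cR}$ and $\Omega$ is a union of rectangles with $u_R\le\Lambda$, then $u(\Omega)\le C_n4^s[u]_{A_{s,\cR}}\Lambda|\Omega|$.
\end{corollary}

\begin{proof}
Let $F=\Omega\cap\{u\le2\Lambda\}$, and apply Lemma \ref{cover} with $g=2\1_F$ and $Y=\Omega$. By \eqref{S}, $\Sigma\lesssim|F|$. Each $Q\in\mathcal G_{1/2}$ has $\av{u^{1-s'}}_Q\ge\frac14(2\Lambda)^{1-s'}$, and hence $u_Q\le4^s[u]_{A_{s,\cR}}\Lambda$.
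\end{proof}

\subsection*{From the weight to Lebesgue measure}

In the next lemma, and in its uses, terms with $\nu_Q=0$ are read as zero.

\begin{lemma}\label{energy}
Let $0<\eta\le\frac12$, $\nu\ge0$ and $0\le\xi\le1$, and let $\Omega$ be a union of rectangles. Then
\[
\sum_{Q\subset\Omega}|Q|\,|d_Q\nu|^2\nu_Q^{\eta-1}\xi_Q^{2n+2}\lesssim_n\eta^{-2n}\sum_{Q\subset\Omega}|Q|\,\nu_Q^{1+\eta}\xi_Q^2\prod_i\rho_i^\xi(Q).
\]
In particular, for $\xi=1$ the left side is at most $C\eta^{-2n}\int_\Omega\nu^{1+\eta}$.
\end{lemma}

\begin{proof}
We claim that for real $D,e$, for $|a|,|b|\le1$ and for integers $1\le k\le n+1$,
\begin{equation}\label{two}
\frac12\sum_\pm(D\pm e)^2(1\pm a)^{\eta-1}(1\pm b)^{2k}\ge D^2+c\eta e^2-C\eta^{-1}b^2D^2 .
\end{equation}
Here $1\pm a=0$ is allowed only if $D\pm e=0$.

First let $b=0$. By concavity, $h_\pm=(1\pm a)^{1-\eta}\le1\pm(1-\eta)a-\eta a^2/16$. Use $x^2/h\ge2xy-hy^2$ with $y=D\pm\tau e$ and $\tau=\eta/17$. The left side of \eqref{two} is then at least
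\[
D^2+\tfrac{\eta}{16}a^2D^2+(2\tau-\tau^2)e^2-2\tau|aDe|\ge D^2+\tau e^2 .
\]
For general $b$, write $(1\pm b)^k=s\pm t$, where $1\le s\le C$ and $|t|\le C|b|$. The case $b=0$, applied to $sD+te$ and $tD+se$, gives the lower bound $D^2+\tau e^2-C|bDe|$. This proves \eqref{two}.

Now let $|D|\le\nu$ and $\xi$ be functions of one variable. Apply \eqref{two} to the averages on the halves of $I$, multiply by $|I|\nu_I^{\eta-1}\xi_I^{2k}$, and sum over the non-leaves $I\subset I_0$. The sum telescopes. With our convention for leaves we get
\[
\sum_{I\subset I_0}|I|\,|d_ID|^2\nu_I^{\eta-1}\xi_I^{2k}\lesssim\eta^{-2}\sum_{I\subset I_0}|I|\,D_I^2\nu_I^{\eta-1}\xi_I^{2k-2}|d_I\xi|^2 .
\]
By the layer cake formula we may insert, on both sides, any factor $\phi(I)\ge0$ that does not decrease as $I$ shrinks.

Apply this in the variables $i=1,\dots,n$ in turn, with the other sides of $Q$ fixed. At step $i$ take $D=\av{d_{Q_{>i}}\nu}_{Q_{<i}}$, average $\nu$ and $\xi$ over the other sides, and take $\phi=\1_{\{Q\subset\Omega\}}\prod_{j<i}\rho_j^\xi(Q)$. The new factor $|d_{Q_i}\xi|^2$ is at most $\rho_i^\xi(Q)$. After $n$ steps we have the stated inequality.
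\end{proof}

For $0\le\nu\le\sigma$ and $0<\delta\le1$, let
\[
\M_\delta\nu(y)=\max\{\nu_R:\ R\ni y,\ \nu_R\ge\delta\sigma_R\},
\]
where an empty maximum is zero. The $A_p$ condition gives
\begin{equation}\label{Ap}
w_Q\le A\,\nu_Q^{1-p}.
\end{equation}

\begin{proposition}\label{compare}
Let $C_0\ge1$ and $0\le\nu\le\sigma$. Let $\Omega$ be a union of rectangles with $\nu_R>1$ and $\sigma_R\le B^{C_0}$. Let $E\subset\Omega$ be a set on which $\M\nu\le H:=C_0\log B$. Then, for some $C_1=C_1(n,p,C_0)$ and $\delta=B^{-C_1}$,
\[
w(E)\lessapprox A^\kappa m,\qquad m:=\max_{1\le t\le1/\delta}t\,|\{\M_\delta\nu>t\}| .
\]
\end{proposition}

\begin{proof}
We will take $C_1\ge C_0$, so that $|\Omega|\le m$. If $\kappa=2$, the claim follows from \eqref{Ap} and Corollary \ref{union} with $\Lambda=A$. Assume that $\kappa=1$, and replace $\nu$ by $\nu\1_\Omega$. Fix $r=1+c/K\le\frac32$ such that Theorem \ref{RH} applies and, if $p<2$, such that $r-1\le(2-p)/2$.

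\textit{Step 1: negligible rectangles.}
By Theorem \ref{RH}, $\sigma^r\in A_{s,\cR}$ for $s=1+r/(p-1)$, with constant at most $B^C$. Corollary \ref{union} therefore gives $\int_\Omega\sigma^r\le B^C|\Omega|$. Put $G=\M(\sigma\1_\Omega)+\sum_iS_i\nu$. By \eqref{S} and the maximal theorem in $L^r$,
\begin{equation}\label{G}
|\{G>L\}|\le B^C|\Omega|/L\qquad(L\ge1).
\end{equation}
Call $Q\subset\Omega$ \emph{$L$-bad} if $|Q\cap\{G>L\}|>|Q|/100$. The union of the $L$-bad rectangles also has measure at most $B^C|\Omega|/L$. Let $Z(\beta,L)$ be the union of those with $\nu_Q\ge\beta$. By \eqref{Ap} and Corollary \ref{union},
\[
w(Z(\beta,L))\le B^C\beta^{1-p}|\Omega|/L .
\]
So, if $\beta$ is bounded below by a fixed power of $1/B$, there is a power $L(\beta)$ of $B$ such that $Z_\beta:=Z(\beta,L(\beta))$ has $w(Z_\beta)\le|\Omega|$.

\textit{Step 2: a first covering.}
Apply Lemma \ref{cover} with $g=\nu$ and $Y=E\setminus Z_{1/2}$. No member of $\mathcal G_{1/2}$ is $L_0$-bad, where $L_0=L(\frac12)$. Hence
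\[
\Sigma\le2\int_{\Omega\cap\{G\le L_0\}}\prod_i(S_i\nu)^2\le2L_0^{2n}|\Omega| .
\]
We obtain a fractional covering $\theta$ of $Y$ by rectangles $R\subset\Omega$ such that
\begin{equation}\label{first}
\nu_R\ge\tfrac12,\qquad\sigma_R\le L_0,\qquad\sum_R\theta_R|R|\le B^C|\Omega| .
\end{equation}

Parameters $\beta\le\frac14$ and $\tau\le\frac1{16}$ will be chosen below. Put $L=L(\beta)$ and $\eta=1/\log B$. Let $U_t$ be the union of the rectangles $Q\subset\Omega$ with $\nu_Q>t$, and let $\xi=1-\1_{U_L}$. Since $U_L\subset\{G>L\}$, a rectangle that is not $L$-bad has $\xi_Q\ge0.99$. In Steps 3 and 4 we show that
\begin{equation}\label{goal}
w(Y\setminus Z_\beta)\lessapprox|\Omega|+A\,\mathcal E,\qquad
\mathcal E:=\sum_{Q\subset\Omega,\ \xi_Q\ge1/2}|Q|\,|d_Q\nu|^2\nu_Q^{\eta-1}.
\end{equation}

\textit{Step 3: the case $p<2$.}
We split each $R$ from \eqref{first} one variable at a time. At stage $i$ we are given a regular piece $Q_{<i}\times R_{\ge i}$. We apply Lemma \ref{stop} on $R_i$ with
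\[
D=\av{d_{Q_{<i}}\nu}_{R_{>i}},\qquad\lambda=|D_{R_i}|/4,\qquad v=\tau D_{R_i}^2 ,
\]
and with $\mathcal Y$ the family of those $I$ for which $\nu$ has average less than $\beta$ on $Q_{<i}\times I\times R_{>i}$. At stage $1$ we have $D_{R_1}=\nu_R$, and there are no forced pieces.

A regular piece $Q_i$ has weight at most $|d_{Q_i}D|^2/(\tau D_{R_i}^2)$. Moreover $d_{Q_i}D$ is the initial average at the next stage, so it is nonzero there and the product of the weights telescopes. A piece $Q$ that is regular at all stages thus has $\nu_Q\ge\beta$ and weight at most
\begin{equation}\label{canon}
4\tau^{-n}|d_Q\nu|^2 .
\end{equation}
Again the bound does not depend on $R$.

Let $e_R$ be the weighted sum of the indicators of the other pieces. On each of them the average of $w$ is at most $2A\beta^{1-p}$, by \eqref{Ap} for the piece or for its parent. The exceptional pieces have weighted volume at most $2ne^{-1/32\tau}|R|$.

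Consider the forced pieces at stage $i$ inside $Q_{<i}\times R_{\ge i}$. Their weight is at most $4\tau^{-n}D_{R_i}^2$. If $Q'=Q_{<i}\times I\times R_{>i}$ is one of them, then
\[
D_{R_i}^2\le4D_I^2\le4\beta^{2-r}D_I^2\,\nu_{Q'}^{r-2}.
\]
These pieces are disjoint, and $x^2y^{r-2}$ is convex for $y>0$. By Jensen's inequality, the weighted volume of all the forced pieces at stage $i$ is at most
\[
16\tau^{-n}\beta^{2-r}\int_{R_{\ge i}}\sum_{Q_{<i}\subset R_{<i}}|Q_{<i}|\,|d_{Q_{<i}}\nu|^2\av\nu_{Q_{<i}}^{r-2}
\lesssim\tau^{-n}\beta^{2-r}K^{2n}\int_R\nu^r .
\]
Here we used Lemma \ref{energy} in $i-1$ variables, with $\xi=1$ and with $r-1$ in place of $\eta$. By Theorem \ref{RH} and \eqref{first}, $\int_R\nu^r\le B^C|R|$. Altogether,
\begin{equation}\label{err}
\sum_R\theta_R\int e_Rw\le B^C|\Omega|\big(\tau^{-n}\beta^{(2-p)/2}+\beta^{1-p}e^{-1/32\tau}\big),
\end{equation}
with $C$ independent of $\beta$ and $\tau$. Choose first $\beta=B^{-C_2}$ and then $\tau=1/(C_3\log B)$, with $C_2$ and $C_3$ large. Then \eqref{err} is $\lessapprox|\Omega|$.

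A final regular piece $Q$ that meets $Y\setminus Z_\beta$ has $\beta\le\nu_Q\le H$ and $\xi_Q\ge0.99$. Since $\beta^{-\eta}\lesssim1$, it satisfies $w_Q\lesssim AH\nu_Q^{\eta-1}$. Average over $R$ as in \eqref{merge}, using \eqref{canon}, and integrate against $w$. This gives \eqref{goal}.

\textit{Step 4: the case $n=2$, $p\ge2$.}
Take $\beta=\frac14$ and perform only the first stage of Step 3. There are no forced pieces, so the error is $\lesssim|\Omega|$ for $\tau=1/(C_3\log B)$. Call $I\times J\subset\Omega$ admissible if $\frac14\le\nu_{I\times J}\le H$ and $\xi_{I\times J}\ge0.99$. For fixed $I$ put $D=d_I\nu$. Let $\mathcal J_{I,k}$ consist of the maximal $J$ among those for which $I\times J$ is admissible and $2^k<|D_J|\le2^{k+1}$. Averaging as in \eqref{merge} and using \eqref{Ap}, we get
\[
w(Y\setminus Z_\beta)\lesssim|\Omega|+\tau^{-1}A\sum_I|I|\sum_k\sum_{J\in\mathcal J_{I,k}}|J|D_J^2 .
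\]
Apply Lemma \ref{stop} on each such $J$, with $\lambda=|D_J|/8$, $v=D_J^2/1000$ and $\mathcal Y=\emptyset$. The exceptional pieces cover less than $|J|/100$. The intervals $J'\subset J$ with $\nu_{I\times J'}>8H$ cover at most $|J|/8$, and those with $\xi_{I\times J'}<\frac12$ cover at most $|J|/50$. The remaining regular pieces $J'$ thus have weighted length at least $|J|/2$. Therefore
\[
|J|D_J^2\lesssim\sum_{J'}|J'|\,|d_{J'}D|^2\lesssim H\sum_{J'}|J'|\,|d_{I\times J'}\nu|^2\nu_{I\times J'}^{\eta-1}.
\]
Since $|D_{J'}|\approx2^k$, each $I\times J'$ occurs a bounded number of times. This proves \eqref{goal}.

\textit{Step 5: the estimate of $\mathcal E$.}
We apply Lemma \ref{energy}. If $Q\subset\Omega$ and $\xi_Q>0$, then $\nu_Q\le L$. Also $L^\eta\lesssim1$ and $\rho_i^\xi\le1$. So the cells contribute at most $C\int_{\Omega\setminus U_L}\nu$ to the sum on the right side of that lemma. Next consider the rectangles whose non-leaf sides are those with $i\in T$, where $T\ne\emptyset$. For such $i$ we have $\rho_i^\xi=\rho_i^{\1_{U_L}}$. As in \eqref{S}, these rectangles contribute at most
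\[
CL\int\prod_{i\in T}(S_i\1_{U_L})^2\lesssim L|U_L| .
\]
Hence
\[
\mathcal E\lessapprox L|U_L|+\int_{\Omega\setminus U_L}\nu\lessapprox|\Omega|+\max_{1\le t\le L}t|U_t| .
\]
Finally, $U_t\subset\{\M_\delta\nu>t\}\cup\{G>t/\delta\}$. By \eqref{G}, if $C_1$ is large enough, then $t|U_t|\le m+|\Omega|$ for $1\le t\le L$. Together with \eqref{goal} and Step 1, this finishes the proof.
\end{proof}

\subsection*{The estimate for Lebesgue measure}

The induction on the dimension needs a more general setting. Let $X$ be a finite set, each point $x$ of which carries a rectangle $b(x)\subset\R^d$. Let $R$ be a rectangle and let $\psi$ be a measure on $\{x:b(x)\subset R\}$. For nonempty $S\subset\{1,\dots,d\}$ put
\[
N_{R,S}(\psi)=\int_{R_S}\ \max_{y\in Q\subset R_S}\frac{\psi\{x:b(x)_S\subset Q\}}{|Q|}\,dy .
\]
We write $N_R$ when $S$ is the full set. We call a nonzero $\psi$ a \emph{$k$-atom for $R$} if $N_R(\psi)\le k\,\psi(X)$.

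\begin{lemma}\label{atoms}
Let $\Psi$ be a measure on $X$ and let $k\ge1$. For each $R$ in a family $\mathcal F$, let $\psi^R\le\Psi$ be a $k$-atom for $R$. Put $\Phi=\max_R\psi^R(X)\1_R/|R|$ and $\ell=\log(3k)$. Then, with $C=C(d)$,
\[
\|\Phi\|_1\le C\ell^Ck\,\Psi(X),\qquad\|\Phi\|_{1,\infty}\le C\ell^Ck^{1-1/d}\,\Psi(X).
\]
\end{lemma}

\begin{proof}
We argue by induction on $d$, and in this proof we omit factors $C\ell^C$ from the symbol $\lesssim$. For the weak estimate, fix $\lambda>0$ and keep only the maximal $R$ with $\psi^R(X)>\lambda|R|$. We must then bound $\lambda|\bigcup R|$.

\textit{Step 1: marginals.}
Fix $R$, $\psi=\psi^R$ and a nonempty $S$. Let $\mathcal H_S$ be the set of functions
\[
h(x)=\sum_{Q\subset R_S}\av{e_Q}_Q\,\1_{\{b(x)_S\subset Q\}},\qquad 0\le e_Q\le\1_Q,\quad\sum_Qe_Q\le1 .
\]
This set is convex and compact, it contains $1$, and $N_{R,S}(\psi)=\max_{h\in\mathcal H_S}\int h\,d\psi$. Taking tensor products of the $e_Q$, we see that $\mathcal H_S\cdot\mathcal H_{S^c}\subset\mathcal H_{\{1,\dots,d\}}$.

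For proper $S$, let $h_S$ maximize $\int\log(1+h)\,d\psi$ over $\mathcal H_S$. This is Kelly's proportional fairness criterion \cite{Ke}. The first order condition and the product property give
\[
\int\frac h{1+h_S}\,d\psi\le\psi(X)\quad(h\in\mathcal H_S),\qquad
\int(1+h_S)(1+h_{S^c})\,d\psi\le4k\,\psi(X).
\]
On a set carrying half of the mass, all the products $(1+h_S)(1+h_{S^c})$ are at most $Ck$. By pigeonholing, there are a set $X'$ with $\psi(X')\gtrsim\psi(X)$ and powers of two $k_S\ge1$ such that $1+h_S\le k_S$ on $X'$ and $k_Sk_{S^c}\le Ck$. The first inequality above then gives $N_{R,S}(\psi\1_{X'})\le k_S\psi(X)$.

Replace each $\psi^R$ by its restriction, and split $\mathcal F$ into at most $C\ell^C$ classes according to the numbers $k_S$. Increasing these numbers if necessary, we may assume that for all $R\in\mathcal F$ and all proper nonempty $S$,
\begin{equation}\label{marg}
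N_R(\psi^R)\lesssim k\,\psi^R(X),\quad N_{R,S}(\psi^R)\lesssim k_S\,\psi^R(X),\quad k\le k_Sk_{S^c}\le Ck .
\end{equation}

Call $T$ \emph{favourable} if it is empty, or if it is a proper nonempty subset with $k_T\ge k^{|T|/d}$. Of two complementary sets, at least one is favourable. For nonempty favourable $T$,
\begin{equation}\label{fav}
k_{T^c}k_T^{1-1/|T|}\le Ck^{1-1/d}.
\end{equation}
Write $P\to R$, with type $T$, if $T$ is favourable, $P_T\subset R_T$ and $R_{T^c}\subset P_{T^c}$. Then $R\to R$, and any two intersecting rectangles are related in at least one direction.

\textit{Step 2: a fractional selection.}
For $\theta\in[0,1]^{\mathcal F}$, let $u_R(\theta)$ be the total mass of $(\psi^R-\sum_{P\to R}\theta_P\psi^P)_+$. By Brouwer's theorem, the map
\[
\theta_R\mapsto\min\big\{1,\ (\theta_R+u_R(\theta)-\tfrac12\psi^R(X))_+\big\}
\]
has a fixed point $\theta$. Since $\theta_R=1$ would force $u_R=0$, we have $\theta_R<1$. Therefore
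\begin{equation}\label{fix}
u_R\le\tfrac12\psi^R(X)\text{ for all }R,\text{ with equality if }\theta_R>0 .
\end{equation}

Fix $x\in X$ and put $a_R=\theta_R\psi^R(\{x\})$. Let $W$ be the sum of $a_R$ over the $R$ with $\sum_{P\to R}a_P<\psi^R(\{x\})$. These rectangles all contain $b(x)$, so any two of them are related. Hence, summing over the same $R$,
\[
W^2\le2\sum_Ra_R\sum_{P\to R}a_P\le2\Psi(\{x\})W .
\]
Summing over $x$ and using \eqref{fix}, we get
\begin{equation}\label{pack}
\sum_R\theta_R\psi^R(X)=2\sum_R\theta_Ru_R\le4\Psi(X).
\end{equation}

By \eqref{fix}, for each $R$ there are a favourable $T$ and measures $\phi^{R,P}\le\theta_P\psi^P$, indexed by the $P\to R$ of type $T$, such that
\[
\sum_P\phi^{R,P}\le\psi^R,\qquad\sum_P\phi^{R,P}(X)\ge2^{-d-1}\psi^R(X).
\]
We bound separately the part of $\Phi$ coming from the rectangles $R$ with a given $T$, and call it $\Phi$ again.

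\textit{Step 3: the case $T=\emptyset$.}
Here $\psi^R(X)\lesssim\sum_{P\supset R}\theta_P\psi^P\{b\subset R\}$. Hence $\|\Phi\|_1\lesssim\sum_P\theta_PN_P(\psi^P)\lesssim k\Psi(X)$, by \eqref{marg} and \eqref{pack}. In the weak estimate, maximality forces $P=R$. So $\theta_R\ge2^{-d-1}$, and \eqref{pack} gives $\lambda\sum|R|\lesssim\Psi(X)$. For $d=1$ this is the only case.

\textit{Step 4: the case $T\ne\emptyset$.}
Put $S=T^c$ and fix $y_S$. Regard $\mathcal F$ as a new space, in which the point $P$ carries the rectangle $P_T$. Define measures on it by
\[
\widetilde\Psi(\{P\})=\theta_P\max_{y_S\in Q\subset P_S}\frac{\psi^P\{b_S\subset Q\}}{|Q|},\qquad
\widetilde\psi^R(\{P\})=\frac{\phi^{R,P}(X)}{|R_S|}\quad\text{for }R_S\ni y_S .
\]
Then $\widetilde\psi^R\le\widetilde\Psi$, because $R_S\subset P_S$ and $\phi^{R,P}$ lives on $\{b\subset R\}$. The measure $\widetilde\psi^R$ lives on $\{P_T\subset R_T\}$, and $\widetilde\psi^R(\mathcal F)/|R_T|\gtrsim\psi^R(X)/|R|$. Since $\phi^{R,P}$ also lives on $\{b\subset P\}$,
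\[
\widetilde\psi^R\{P:P_T\subset Q\}\le\psi^R\{b_T\subset Q\}/|R_S| .
\]
By \eqref{marg}, $\widetilde\psi^R$ is therefore a $C\ell^Ck_T$-atom for $R_T$. If several $R$ have the same $R_T$, keep the one with the heaviest atom. The induction hypothesis gives
\[
\|\Phi(y_S,\cdot)\|_1\lesssim k_T\widetilde\Psi(\mathcal F),\qquad
\|\Phi(y_S,\cdot)\|_{1,\infty}\lesssim k_T^{1-1/|T|}\widetilde\Psi(\mathcal F).
\]
Finally,
\[
\int\widetilde\Psi(\mathcal F)\,dy_S=\sum_P\theta_PN_{P,S}(\psi^P)\lesssim k_S\Psi(X).
\]
Integrating in $y_S$ and using \eqref{marg} and \eqref{fav} completes the induction.
\end{proof}

\begin{proposition}\label{lebesgue}
Let $C_1>0$, $\delta=B^{-C_1}$ and $0\le\nu\le\sigma$. Then
\[
\|\M_\delta\nu\|_1\lessapprox K\|\nu\|_1,\qquad\|\M_\delta\nu\|_{1,\infty}\lessapprox K^{1-1/n}\|\nu\|_1 .
\]
\end{proposition}

\begin{proof}
Let $X$ be the set of cells, with $b(x)=x$. Let $\Gamma(\delta)$ be the supremum of $N_R(\nu\1_R)/\nu(R)$ over all $0\le\nu\le\sigma$ and all $R$ with $\nu_R\ge\delta\sigma_R$. Clearly $\Gamma(\delta)\le K/\delta$. Lemma \ref{atoms}, with $\Psi=\nu$ and $\psi^R=\nu\1_R$, gives
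\[
\|\M_\delta\nu\|_1\le\Lambda\Gamma(\delta)\|\nu\|_1,\qquad\|\M_\delta\nu\|_{1,\infty}\le\Lambda\Gamma(\delta)^{1-1/n}\|\nu\|_1
\]
for all $\delta\ge B^{-C_1}$, where $\Lambda=C(\log B)^C$.

Let $t\ge1$ and $\nu_R\ge(\delta/t)\sigma_R$. Separating the rectangles $Q\subset R$ with $\nu_Q\ge\delta\sigma_Q$ from the others, we find
\[
N_R(\nu\1_R)\le\|\M_\delta(\nu\1_R)\|_1+\delta K\sigma(R).
\]
Thus $\Gamma(\delta/t)\le\Lambda\Gamma(\delta)+Kt$. Start from $\Gamma(1)\le K$ and iterate $j$ times with $t=B^{C_1/j}$. We get $\Gamma(B^{-C_1})\le(2\Lambda)^jB^{C_1/j}K$. Since $j$ is arbitrary, $\Gamma(B^{-C_1})\lessapprox K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, Part 1)]
\textit{The case $q=p$, and the weak type.}
Write the test function as $f\sigma$ with $f\ge0$. Its $L^p(w)$ norm is $\|f\|_{L^p(\sigma)}$. Fix $s=(1+p)/2$. We first note that for $g\ge0$,
\begin{equation}\label{tail}
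\int\max_{R\ni y}\big(\sigma_R^{p-s}\av{g\sigma}_R^s\big)\,w(y)\,dy\le B^C\int g^s\sigma .
\end{equation}
Indeed, $\sigma_R\le A^{1/(p-1)}\exp\av{\log\sigma}_R$. By Jensen's inequality, the maximum is at most $B^C(\M F)^p$, where $F^p=\sigma^{p-s}\M(g\sigma)^s$. Now apply \eqref{known} first to $w\in A_{p,\cR}$ and then to $\sigma^{1-s}\in A_{s,\cR}$. The constant of the latter weight is at most $[\sigma]_{A_{p',\cR}}^{s-1}\le B^C$.

For each $y$ with $\M(f\sigma)(y)>0$, choose $R\ni y$ attaining this maximum. Choose $j$ with $2^j<\av{f\sigma}_R/\sigma_R\le2^{j+1}$. Let $J$ be an integer of size $C\log B$, and put $f_j=f\1_{\{f>2^{j+J}\}}$. By \eqref{tail}, the points $y$ with $\av{f_j\sigma}_R\ge\frac14\av{f\sigma}_R$ contribute to $\int\M(f\sigma)^pw$ at most
\[
B^C\sum_j2^{j(p-s)}\int f_j^s\sigma\le B^C2^{-J(p-s)}\int f^p\sigma\le\int f^p\sigma ,
\]
provided that the constant in $J$ is large.

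Consider any other $y$. The set $\{f\le2^{j-1}\}$ accounts for at most half of $\av{f\sigma}_R$. So there is $k\in[j-1,j+J)$ such that $\nu^k=\sigma\1_{\{2^k<f\le2^{k+1}\}}$ satisfies
\[
2^k\av{\nu^k}_R\le\M(f\sigma)(y)\le8(J+1)\,2^k\av{\nu^k}_R .
\]
In particular, $\sigma_R\le B^C\av{\nu^k}_R$ and $\M\nu^k(y)\le8(J+1)\av{\nu^k}_R$.

For $\lambda\in2^{\mathbb Z}$, let $E_{k,\lambda}$ be the set of such $y$ with this $k$ and with $\lambda<\av{\nu^k}_R\le2\lambda$. Apply Proposition \ref{compare} to $\nu^k/\lambda$ and the weight $\lambda^{p-1}w$, whose dual weight is $\sigma/\lambda$. This gives
\[
\lambda^pw(E_{k,\lambda})\lessapprox A^\kappa\max_{\lambda\le t\le\lambda/\delta}t\,|\{\M_\delta\nu^k>t\}| .
\]
By Proposition \ref{lebesgue},
\[
\sum_\lambda\lambda^pw(E_{k,\lambda})\lessapprox A^\kappa K\|\nu^k\|_1,\qquad
\sup_\lambda\lambda^pw(E_{k,\lambda})\lessapprox A^\kappa K^{1-1/n}\|\nu^k\|_1 .
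\]
On $E_{k,\lambda}$ we have $2^k\lambda<\M(f\sigma)\le16(J+1)2^k\lambda$, and $\sum_k2^{kp}\|\nu^k\|_1\le\int f^p\sigma$. The first estimate therefore yields \eqref{m1} for $q=p$. For each $k$, a set $\{t<\M(f\sigma)\le2t\}$ meets only $O(\log J)$ of the sets $E_{k,\lambda}$. So the second estimate yields \eqref{m2}.

\textit{The case $q\ne p$.}
Let $N_s$ and $N_w$ be the strong and weak norms of $\MR$ on $L^p(w)$. We show that
\begin{equation}\label{lor}
\|\MR\|_{L^{p,q}(w)}\lesssim(K\log B)^{|\frac1p-\frac1q|}N_s^\vartheta N_w^{1-\vartheta},\qquad\vartheta=\min(1,p/q).
\end{equation}
Inserting the bounds just proved then gives \eqref{m1}.

Let $r=1+c/K$ and $p_0=1+(p-1)/r$, so that $p-p_0\approx1/K$. By Theorem \ref{RH}, $[w]_{A_{p_0,\cR}}\lesssim A$. Thus $\|\MR\|_{L^{p_0}(w)}^{p_0}\le B^C$. Choose an integer $J\approx K\log B$ such that $T=2^J$ satisfies $T^{p-p_0}\ge4B^C$. For $f\ge0$ put
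\[
x_i=2^{ip}w(\{\MR f>2^i\}),\quad y_i=2^{ip}w(\{f>2^i\}),\quad a_j=\int_{\{T^j<f\le T^{j+1}\}}f^pw .
\]
For $i$ in the block $jJ<i\le(j+1)J$, split $f$ at the heights $T^{j-1}$ and $T^{j+2}$. The lowest part is at most $2^{i-2}$. Use the $L^p$ bounds for the middle part and the $L^{p_0}$ bound for the top part. With $b_j=\sum_{k\ge j-1}2^{j-k}a_k$, we obtain
\[
\sum_{i\in\text{block }j}x_i\lesssim N_s^pb_j,\qquad\max_{i\in\text{block }j}x_i\lesssim N_w^pb_j .
\]
Let $\varrho=q/p$. By H\"older's inequality in each block,
\[
\|x\|_{\ell^\varrho}\lesssim J^{(1/\varrho-1)_+}(N_s^\vartheta N_w^{1-\vartheta})^p\,\|b\|_{\ell^\varrho}.
\]
Since $a_j\lesssim\sum_{jJ\le i<(j+1)J}y_i$, we also have
\[
\|b\|_{\ell^\varrho}\lesssim\|a\|_{\ell^\varrho}\lesssim J^{(1-1/\varrho)_+}\|y\|_{\ell^\varrho}.
\]
The norms of $x$ and $y$ are comparable to the $p$-th powers of the Lorentz norms of $\MR f$ and $f$. This proves \eqref{lor}.
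\end{proof}

\begin{proof}[Proof of the upper bounds in Corollary \ref{pure}]
If $\kappa=1$, they follow from Theorem \ref{main} and \eqref{known}. For $p=2$ we extrapolate from $p_0=2-\theta$, with $\theta>0$ small.

Let $F$ be $\MR f$ or $\lambda\1_{\{\MR f>\lambda\}}$. The operator $\MR$ has norm at most $B^C$ on $L^2(\sigma)$. So the Rubio de Francia iteration gives $h\ge F/\|F\|_{L^2(w)}$ with $\|h\|_{L^2(w)}\le2$ and $\MR(hw)\le B^Chw$. By H\"older's inequality, $u=w^{1-\theta}(hw)^\theta$ satisfies $[u]_{A_{p_0,\cR}}\le A^{1-\theta}B^{C\theta}$. Moreover,
\[
\|F\|_{L^2(w)}\le\|F\|_{L^{p_0}(u)},\qquad\|f\|_{L^{p_0}(u)}\le2\|f\|_{L^2(w)} .
\]
Apply the estimates at $p_0$ and let $\theta$ be small. We get $N_s\lessapprox A$ and $N_w\lessapprox A^{1-1/2n}$. The Lorentz bound follows from \eqref{lor} and $K\lesssim A$.
\end{proof}

\section{Optimality}

\begin{proof}[Proof of Theorem \ref{main}, Part 2), and of the last claim of Corollary \ref{pure}]
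For all $n,p,q$ and arbitrarily large $T$, we exhibit weights with
\begin{equation}\label{ex}
[w]_{A_{p,\cR}}\lesssim T^{p-1},\qquad[\sigma]_{A_{\infty,\cR}}\lesssim T,\qquad\|\MR\|_{L^{p,q}(w)}\gtrsim T^{\frac1{p'}+\gamma}.
\end{equation}
We also exhibit weights with the same constants whose weak norm is at least $cT^{\frac1{p'}+\frac1p(1-\frac1n)}$. All the optimality claims follow from this. By \eqref{known}, the first estimate in \eqref{ex} implies the second.

\textit{The case $q\le p$.}
In \cite[Section 4]{ADNOP} there are weights on the line with $[w]_{A_p}\approx T^{p-1}$ for which the maximal operator has norm at least $cT^{1/p'+1/q}$ on $L^{p,q}(w)$. Regard them as functions of $x_1$, and multiply the test function by the indicator of $[0,1]^{n-1}$.

\textit{The case $q\ge p$, and the weak type.}
We combine a product weight, akin to the one in \cite{L}, with a singularity along diagonal hyperplanes. Let $m$ be a large integer and $T=m^n$. Define
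\begin{gather*}
\varphi(t)=\max\Big(\frac1{1+|t|},\,2^{-m}\Big),\qquad s_0(t)=\min\Big(2^T,\frac1{\operatorname{dist}(t,\mathbb Z)}\Big),\\
u(x)=\prod_i\varphi(x_i),\qquad s(x)=s_0(x_1+\dots+x_n)\prod_i(1+|x_i|)^{-2}.
\end{gather*}
Let $\sigma=u+s$ and $w=\sigma^{1-p}$. We claim that $\MR\sigma\lesssim T\sigma$, which gives the first estimate in \eqref{ex}.

On the line, the maximal functions of $\varphi$, $s_0$ and $(1+|t|)^{-2}$ are at most $Cm\varphi$, $CTs_0$ and $C\varphi$ respectively. In particular $\MR u\lesssim Tu$. Let $x\in R$. If all the sides of $R$ are at most $1$, the product factor in $s$ is comparable to a constant on $R$. Averaging first along the longest side, we get $\av s_R\lesssim Ts(x)$. If some side is longer than $1$, we average first along that side. Since $s_0$ has mean $O(T)$ on every interval of length at least $1$,
\[
\av s_R\lesssim T\Big\langle\prod_i(1+|y_i|)^{-2}\Big\rangle_R\lesssim Tu(x).
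\]
This proves the claim.

Take $f=\sigma\1_{[0,1]^n}$. On the unit cube $\sigma\approx s_0(x_1+\dots+x_n)$. Hence $\int f\approx T$ and $w(\{f>t\})\lesssim\min(1,t^{-p})$, and the set $\{f>t\}$ is empty for $t>C2^T$. Therefore $\|f\|_{L^{p,q}(w)}\lesssim T^{1/q}$ for every $q$.

For $k\in\{0,\dots,m\}^n$, let $P_k=\prod_i[2^{k_i},2^{k_i+1})$ and $|k|=\sum_ik_i$. On $P_k$ we have $\MR f\gtrsim T2^{-|k|}$. On half of $P_k$ the factor $s_0$ is at most $4$, and there $\sigma\lesssim2^{-|k|}$. Thus $w(P_k)\gtrsim2^{p|k|}$. For $m/2\le j\le m$ there are at least $cm^{n-1}$ indices with $|k|=j$, so
\[
(T2^{-j})^p\,w(\{\MR f>cT2^{-j}\})\gtrsim T^pm^{n-1}.
\]
It follows that $\|\MR f\|_{L^{p,q}(w)}\gtrsim T\,m^{\frac{n-1}p+\frac1q}$. Dividing by $\|f\|_{L^{p,q}(w)}$, we obtain
\[
\|\MR\|_{L^{p,q}(w)}\gtrsim T^{1+(1-\frac1n)(\frac1p-\frac1q)}=T^{\frac1{p'}+\gamma}.
\]
Taking $q=\infty$ for $\MR f$ and dividing by $\|f\|_{L^p(w)}\lesssim T^{1/p}$ gives the lower bound for the weak norm.
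\end{proof}

\end{document}
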